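\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[left=3cm,right=3cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qal}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\widehat{h}}
\newcommand{\hW}{h_{\mathrm{W}}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\en}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\mat}{Mat}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
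\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Unlikely intersections with exceptional fibers]{Unlikely intersections with exceptional fibers of an abelian scheme and a height bound from \'etale covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a curve $\cC$ in a non-isotrivial abelian scheme of relative dimension $g$ over a curve, all defined over $\Qal$, whose generic point generates the generic fiber. Ferrigno proved that only finitely many points of $\cC$ lie in a proper algebraic subgroup of a CM fiber. The Zilber--Pink conjecture predicts the same for all fibers with extra endomorphisms. We prove this for subgroups of dimension less than $g/2$, and for all proper subgroups as soon as $\cC$ passes through one torsion point. We also prove it for fibers with a single CM factor outside the constant part, and for abelian surface schemes over complete curves. As a consequence, Pink's conjecture holds for $\cC$ whenever $g\leq 3$. The main new tool is a height bound, logarithmic in the degree, which does not require the subgroups to come from the generic fiber.
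\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a smooth irreducible curve $S$, an abelian scheme $\pi:\cA\to S$ of relative dimension $g\geq1$ and a closed irreducible curve $\cC\subseteq\cA$, all defined over a number field $k\subseteq\C$. We write $\cA_s$ for the fiber over $s$ and $\cA_{\bar\eta}$ for the geometric generic fiber. Our standing hypothesis is the following.
\begin{enumerate}[label=($*$)]
\item The curve $\cC$ lies neither in a fiber nor, even after a finite base change, in a proper flat subgroup scheme of $\cA$.
\end{enumerate}
Equivalently, $\cC$ dominates $S$ and the multiples of its generic point are Zariski dense in $\cA_{\bar\eta}$. For $P\in\cC(\C)$, let $\delta(P)$ be the dimension of the smallest algebraic subgroup of $\cA_{\pi(P)}$ containing $P$. By $(*)$, every point with $\delta(P)<g$ is algebraic.

Pink's conjecture \cite[Conjecture 6.1]{Pin05} predicts that only finitely many $P$ satisfy $\delta(P)\leq g-2$. For $g=2$ it concerns torsion points and is a theorem of Masser and Zannier (see \cite{MZ20}). For arbitrary $g$, Barroero and Capuano \cite{BC20}, building on \cite{HP16}, proved that the flat subgroup schemes of codimension at least $2$ together contain only finitely many points of $\cC$. What remains are the subgroups which do not come from the generic fiber. They occur only in the fibers with
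$$\operatorname{rank}\en(\cA_s)>\operatorname{rank}\en(\cA_{\bar\eta}),$$
which we call \emph{exceptional}. Being exceptional is already a special condition on $s$, so the Zilber--Pink conjecture predicts that the set
$$\cE=\{P\in\cC(\C):\ \cA_{\pi(P)}\text{ is exceptional and }\delta(P)<g\}$$
is finite. Together with \cite{BC20}, this would imply Pink's conjecture for $\cC$.

The closest result is due to Ferrigno \cite[Theorem 1.1]{Fer26a}: if $\cA$ is not isotrivial, then only finitely many points of $\cE$ lie in CM fibers. Barroero \cite{Bar19} had proved this for fibered powers of an elliptic scheme. Other results concern the fibers in one isogeny class \cite{Dil21}, and isogenies between two elliptic schemes under additional hypotheses on the curve \cite{Fer26b}. The recent theorems for subvarieties of higher dimension deal with flat subgroup schemes \cite{BCGT26} or with a fixed abelian variety \cite{OAI26a}, so they do not involve exceptional fibers. (According to \cite{Sem26}, Alp\"oge has announced a proof of the general Zilber--Pink conjecture without publishing it. Nothing below depends on this.)

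We weaken the CM hypothesis in Ferrigno's theorem and, in a large range, remove it. Let $\cA'$ be the \emph{variable part} of $\cA$, that is, its quotient by the largest isotrivial abelian subscheme, and put
$$\delta_0=\min\{\delta(Q):Q\in\cC(\C)\}.$$

\begin{theorem}\label{thm:main}
Assume $(*)$. There are only finitely many $P\in\cC(\C)$ which lie in a proper algebraic subgroup of $\cA_{\pi(P)}$ and satisfy at least one of the following conditions:
\begin{enumerate}[label=(\alph*)]
\item $\cA_{\pi(P)}$ is exceptional and $\delta(P)+\delta_0<g$;
\item $\cA'_{\pi(P)}$ has a non-zero abelian subvariety with complex multiplication.
\end{enumerate}
\end{theorem}

Ferrigno's theorem is the case of (b) in which the whole fiber has CM. In (a) there is no condition on the type of the extra endomorphisms, on the monodromy of $\cA$ or on its degenerations. Since $\delta_0\leq\delta(P)$, the inequality in (a) always holds when $\delta(P)<g/2$.

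\begin{corollary}\label{cor:main}
Assume $(*)$.
\begin{enumerate}
\item If $\cC$ contains a torsion point of some fiber, then $\cE$ is finite.
\item If $g\geq2$, then $\cC$ has finite intersection with the union of all algebraic subgroups of dimension less than $g/2$ of all the fibers of $\cA$.
\item Pink's conjecture holds for $\cC$ if $g\leq3$, and it holds for every $g$ if $\delta_0\leq1$.
\end{enumerate}
\end{corollary}

The difficulty is to bound the height of $\pi(P)$. Silverman's specialization theorem \cite{Sil83} only sees relations with coefficients in $\en(\cA_{\bar\eta})$, and for CM fibers the bound in \cite{Fer26a} rests on Tsimerman's estimates \cite{Tsi18}. We prove a bound which applies to arbitrary subgroups. Let $h$ be a Weil height attached to an ample divisor on the smooth completion $\overline S$ of $S$.

\begin{theorem}\label{thm:height}
Assume $(*)$ and let $P_0\in\cC(\Qal)$. There is a constant $c$ such that
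$$h(\pi(P))\leq c\,\bigl(1+\log[k(P):k]\bigr)$$
for every $P\in\cC(\Qal)$ with $\delta(P)+\delta(P_0)<g$.
\end{theorem}

\begin{remark}
The inequality $\delta(P)+\delta(P_0)<g$ cannot be relaxed in Theorem \ref{thm:height}. Let $E$ be an elliptic curve, let $b\in E(k)$ have infinite order, and take $S=E$, $\cA=E^2\times S$ and the section $x\mapsto(x,b)$. At the points $x=nb$ we have $\delta=1$, degree $1$ and unbounded height. For constant families, our range of dimensions is that of the Manin--Demjanenko theorem \cite[\S5.2]{Ser97}.
\end{remark}

For two classes of abelian surface schemes, a separate argument covers the remaining case $\delta(P)=\delta_0=1$.

\begin{theorem}\label{thm:surfaces}
Assume $(*)$ and $g=2$. Then $\cE$ is finite in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $\cA$ has potentially good reduction at every point of $\overline S$;
\item $\cA$ is isogenous to a product of two non-isotrivial elliptic schemes whose $j$-invariants have no common pole on $\overline S$.
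\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove that $\cE$ is finite in general. Outside Theorem \ref{thm:surfaces}, we leave open the points with $\delta(P)\geq g-\delta_0$ for which $\cA'_{\pi(P)}$ has no CM factor. By Proposition \ref{prop:criterion}, the only missing ingredient for them is a height bound polynomial in the degree. We also do not consider subgroups of codimension $1$ in fibers which have a smaller Mumford--Tate group but no extra endomorphism.
\end{remark}

Here is the idea of the proof of Theorem \ref{thm:height}. We may assume that $\cC$ is the image of a section $\sigma$, which defines a local system $\Lambda$ of rank $2g+1$ on $S$. The subgroup generated by $\sigma(s)$ gives a subspace $W_s$ of $\Lambda_s\otimes\Q$ of dimension $2\delta(\sigma(s))+1$. Let $s_0=\pi(P_0)$. If $s$ is close to $s_0$ at some place, then $W_s$ meets $W_{s_0}$ after parallel transport. At a finite place of good reduction, the reason is that points over finite fields are torsion. On the other hand, monodromy can move the two subspaces apart, and a compactness argument shows that this is already visible on a finite \'etale cover $S'\to S$ independent of $s$. Hence $s$ has a lift to $S'$ which stays away from a fixed point of $S'$ at every place, and such a lift has small height.

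The last step is a simple instance of Runge's method; compare \cite{Bom83,BP11}. The use of one point of the intersection as a center for the others comes from the $G$-function approach to the Zilber--Pink conjecture, see \cite{DOP25,Pap26}. The height inequality behind Theorem \ref{thm:main}(b) follows from the positivity of the Hodge bundle, in the spirit of the asymmetry argument of \cite{HP12}. We claim no novelty for this ingredient; fibers with a CM factor on Hodge generic curves in the Siegel threefold are treated in \cite{DO21,OAI26b}. To pass from height bounds to finiteness we use the Pila--Zannier strategy \cite{PZ08} as in \cite{BC20,Fer26a}, with the matrix of an extra endomorphism in the role played by the CM period matrix in \cite{Fer26a}.

Sections \ref{sec:prelim} and \ref{sec:red} contain preliminaries and reductions, and Section \ref{sec:count} contains the point counting. The two height bounds are proved in Sections \ref{sec:height} and \ref{sec:CM}, and the finiteness statements in Sections \ref{sec:proof} and \ref{sec:surfaces}.

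\subsubsection*{Notation} Unless we say otherwise, the letter $c$ and the constants implied by $\ll$ and $O(\cdot)$ are positive and depend only on the fixed data, never on the varying point. The value of $c$ may change from line to line. The absolute logarithmic Weil height of an algebraic number is denoted by $\hW$, and the stable Faltings height by $h_F$. Absolute values on number fields extend the usual ones on $\Q$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Endomorphisms and relations}
Let $A$ be a principally polarized complex abelian variety of dimension $g$, with Rosati involution $\dagger$. For $f\in\en(A)\otimes\Q$ we put $\nm{f}^2=\tr(f^\dagger f\mid H_1(A,\Q))$. The polarization gives a Hermitian metric on $\Lie A=H_1(A,\R)$, for which the operator norm of $f$ is at most $\nm f$. For an abelian subvariety $X$, let $\chi(X)$ be the covolume of $H_1(X,\Z)$ in $\Lie X$. It is the square root of the degree of the induced polarization, hence a positive integer.

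For $f\in\en(A)$, the product of the covolumes of the kernel and of the image of $f$ on $H_1(A,\Z)$ is the product of the non-zero singular values of $f$. The image has covolume at least $\chi(f(A))\geq1$, so
\begin{equation}\label{eq:chi}
\chi\bigl((\ker f)^0\bigr)\leq\max\{1,\nm f\}^{2g}.
\end{equation}
If $A$ is defined over $\Qal$, we let $\hh$ be the N\'eron--Tate height of a symmetric line bundle inducing twice the polarization. The next statement collects known estimates; compare \cite[Lemma 9.2]{Fer26a} and \cite{BCGT26}.

\begin{proposition}\label{prop:arith}
Suppose that $A$, its polarization and its endomorphisms are defined over a number field $K$. Let $P\in A(K)$, let $H$ be the identity component of the Zariski closure of $\Z P$, and let $T\geq\max\{2,[K:\Q],h_F(A),\hh(P)\}$. Then, for some $c=c(g)$:
\begin{enumerate}
\item $\en(A)$ has a $\Z$-basis whose elements have norm at most $T^c$;
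\item there is $f\in\en(A)$ with $f(P)=0$, $(\ker f)^0=H$ and $\nm f\leq T^c$;
\item $\chi(H)\leq T^c$, and $\chi(X)\leq T^c$ for every isotypic component $X$ of $A$.
\end{enumerate}
\end{proposition}
\begin{proof}
By theorems of Gaudron and R\'emond, the covolume of $\en(A)$ is at most $T^c$ \cite[Th\'eor\`eme 1.9]{GR23}, the group $A(K)_{\mathrm{tors}}$ has order at most $T^c$, and the non-torsion points of $A(K)$ have height at least $T^{-c}$ \cite[Th\'eor\`emes 1.2 and 1.3]{GR25}. Non-zero endomorphisms have norm at least $1$, so Minkowski's second theorem gives a basis $e_1,\dots,e_m$ as in (1).

We have $\hh(e_i(P))\leq\nm{e_i}^2\hh(P)\leq T^c$ by \cite[Theorem 1.4]{Fer26a}. Masser \cite[Theorem A]{Mas88} showed that the relations among $m$ points of $A(K)$ of height at most $q$ are generated by vectors with entries at most $m^{m-1}\#A(K)_{\mathrm{tors}}\,(q/\mu)^{(m-1)/2}$, where $\mu\leq q$ is a positive lower bound for the height of non-torsion points. Thus the annihilator of $P$ in $\en(A)$ is generated as a group by elements $f_1,\dots,f_r$ of norm at most $T^c$, with $r\leq m$. By Poincar\'e reducibility, $\Lie H$ is the common kernel of the $f_i$ on $\Lie A$. Hence $f=\sum f_i^\dagger f_i$ satisfies (2), and \eqref{eq:chi} bounds $\chi(H)$.

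Let $\epsilon=\epsilon^\dagger$ be the central idempotent with image $X$. For $e\in\en(A)$, the trace of $\epsilon e$ is the trace of $e$ on $H_1(X,\Z)$, which is an integer. So $\epsilon$ lies in the lattice dual to $\en(A)$, and $\Delta\epsilon\in\en(A)$, where $\Delta\leq T^c$ is the Gram determinant of $\en(A)$. Now apply \eqref{eq:chi} to $\Delta(1-\epsilon)$.
\end{proof}

\subsection{Uniformization}\label{sec:unif}
Let $\mathfrak A_g\to\mathbb A_g$ be the universal principally polarized abelian variety with level-$3$-structure, and let $\mathbf u:\mathbb H_g\times\C^g\to\mathfrak A_g(\C)$ be its universal covering. For $\tau\in\mathbb H_g$ we write $\Pi=(\tau,\mathbf 1_g)$. Let $\mathcal F_g$ be the set of pairs $(\tau,\Pi b)$ with $\tau$ in a Siegel fundamental domain for $\Gamma(3)$ and $b\in[0,1)^{2g}$. The restriction of $\mathbf u$ to $\mathcal F_g$ is surjective, and it is definable by \cite{PS13}. Here and below, definability refers to the o-minimal structure $\R_{\mathrm{an,exp}}$.

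Let $A=\C^g/\Pi\Z^{2g}$ with $\tau$ in this domain, and let $y\geq1$ bound the entries of the imaginary part of a Siegel reduced period matrix of $A$. By \cite[Corollary 5.4]{Fer26a}, the matrix $(f_{ij})$ of $f\in\en(A)$ in the basis formed by the columns of $\Pi$ satisfies
\begin{equation}\label{eq:matrix}
\max|f_{ij}|\ll y^{c}\nm f .
\end{equation}
If $A$ is defined over a number field $K$, Masser's matrix lemma (see \cite{Aut13}) allows us to take $y\ll[K:\Q]\max\{1,h_F(A)\}$. Over a compact subset of $\mathbb A_g(\C)$ we can take $y\ll1$.

\subsection{Point counting}
We use the following case of a theorem of Habegger and Pila.

\begin{proposition}[{\cite[Corollary 7.2]{HP16}}]\label{prop:HP}
Let $Y\subseteq\R^m\times\R^n$ be definable and let $\eps>0$. There is $c=c(Y,\eps)$ with the following property. Let $M\geq1$, and suppose that the points $(x,x')\in Y$ with $x\in\Z^m\cap[-M,M]^m$ give more than $cM^\eps$ values of $x'$. Then there is a real analytic path $(0,1)\to Y$ whose first component is semialgebraic and whose second component is not constant.
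\end{proposition}

\section{Reduction to a section and its monodromy}\label{sec:red}

\subsection{Reductions}
The function $\delta$, the exceptional fibers and the conditions in our theorems are unaffected by isogenies and by finite surjective base changes. Such a base change alters degrees by a bounded factor, and replaces $h$ by a comparable height. We pull back to the normalization of $\cC$, pass to a finite \'etale cover, apply isogenies and enlarge $k$. We may then assume that $\cC$ is the image of a section $\sigma:S\to\cA$, and that $\cA$ and $\cA'$ are principally polarized with level-$3$-structures defined over $k$. By \cite{Sil92}, all endomorphisms of $\cA_s$ and $\cA'_s$, and hence all their abelian subvarieties, are defined over $k(s)$. Likewise $\en(\cA_{\bar\eta})=\en(\cA/S)$. An endomorphism of a fiber is called \emph{extra} if it does not lie in the image of $\en(\cA/S)\otimes\Q$.

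Let $H_s$ be the identity component of the Zariski closure of $\Z\sigma(s)$. We write $\delta(s)=\dim H_s$ and regard $\cE$ as a subset of $S(\Qal)$. We normalize $h$ so that $h\geq2$, and set
$$d(s)=\max\{2,[k(s):k]\},\qquad T(s)=d(s)h(s).$$
We have $h_F(\cA_s),h_F(\cA'_s)\ll h(s)$ by \cite[\S3]{Fal83} and $\hh(\sigma(s))\ll h(s)$ by \cite{Sil83}. So Proposition \ref{prop:arith} applies to $(\cA_s,\sigma(s))$ and to $(\cA_s',0)$, with bounds of the form $T(s)^c$.

\subsection{The local system of the section}\label{sec:locsys}
For $s\in S(\C)$ put $V_s=H_1(\cA_s,\Z)$ and
$$\Lambda_s=\{(u,n)\in\Lie\cA_s\times\Z:\ \exp(u)=n\sigma(s)\},\qquad \nu(u,n)=n.$$
This is the homology of the $1$-motive $[\Z\to\cA_s]$ defined by $\sigma(s)$ \cite[\S10]{Del74}. We get an exact sequence of local systems
$$0\longrightarrow V\longrightarrow\Lambda\stackrel{\nu}{\longrightarrow}\Z\longrightarrow0 .$$
Let $W_s\subseteq\Lambda_s\otimes\Q$ be the span of the pairs $(u,n)$ with $u\in\Lie H_s$. Then $W_s\cap\ker\nu=H_1(H_s,\Q)$, and $\nu(W_s)=\Q$ because a non-zero multiple of $\sigma(s)$ lies in $H_s$. An endomorphism $f$ with $f(\sigma(s))=0$ defines a homomorphism
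$$\tilde f:\Lambda_s\to V_s,\qquad(u,n)\mapsto f(u).$$
If moreover $(\ker f)^0=H_s$, then $W_s$ is the kernel of $\tilde f$ on $\Lambda_s\otimes\Q$.

Choose a base point $s_0$. Let $\Gamma\subseteq\GL(\Lambda_{s_0})$ be the monodromy group and let $G$ be its Zariski closure over $\Q$. After one more finite \'etale base change, we assume that $G$ is connected. The elements of $G$ which act trivially on $V_{s_0}$ are the maps $\lambda\mapsto\lambda+\nu(\lambda)u$, with $u$ in a vector subspace $U\subseteq V_{s_0}\otimes\Q$. This subspace is stable under $\Gamma$, so it defines a local subsystem with fibers $U_s$.

\begin{lemma}\label{lem:monodromy}
For every $s\in S(\C)$ we have $U_s+H_1(H_s,\Q)=V_s\otimes\Q$.
\end{lemma}
\begin{proof}
By Andr\'e's theorem \cite[Theorem 1]{And92}, at a very general point $t$ the connected monodromy group is normal in the Mumford--Tate group of the mixed Hodge structure $\Lambda_t$. Hence $U_t$ is a Hodge substructure of $V_t\otimes\Q$, and $U$ is the homology of an abelian subscheme $\cG\subseteq\cA$.

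The group $G/U$ is the algebraic monodromy group of $V$, so it is semisimple \cite[\S4.2]{Del71}. It acts on $(\Lambda\otimes\Q)/U$, and therefore fixes a vector on which $\nu$ does not vanish. By the theorem of the fixed part \cite{SZ85}, the invariants form a constant variation of mixed Hodge structure. This means that a non-zero multiple of the image of $\sigma$ in $\cA/\cG$ is a constant section of the constant part of $\cA/\cG$. By $(*)$, it follows that $\cA/\cG=B\times S$ for an abelian variety $B$, and that this constant section is a point with Zariski dense multiples in $B$. So $H_s\to B$ is surjective for every $s$.
\end{proof}

The section gives a morphism $S\to\mathfrak A_g$. On a small disc in $S(\C)$, let $(\tau,z)$ be a holomorphic lift of it to $\mathbb H_g\times\C^g$. The columns of $\Pi$ form a flat basis of $V$, which identifies $U$ with a subspace of $\Q^{2g}$. We need the following form of the algebraic independence of abelian logarithms (compare \cite{And92} and \cite[Lemma 2.1]{Fer26a}).

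\begin{lemma}\label{lem:transc}
Suppose that $\alpha z=\beta$, where the entries of the row vector $\alpha$ and the scalar $\beta$ are algebraic over $F=\C(\tau)$. Then $\alpha\Pi u=0$ for all $u\in U$.
\end{lemma}
\begin{proof}
View the row space of $(\tau,\mathbf 1_g,z)$ as a point of the Grassmannian of $g$-dimensional quotients of $\Lambda\otimes\C$. The Zariski closure of the image of the disc contains all analytic continuations. Hence it is stable under $\Gamma$, and so under $G(\C)$. In particular, every polynomial relation between $\tau$ and $z$ also holds for $\tau$ and $z+t\Pi u$, for all $t\in\C$.

Let $(\alpha_j,\beta_j)$ be the conjugates of $(\alpha,\beta)$ over $F$. The polynomial $\prod_j(\alpha_jZ-\beta_j)$ has coefficients in $F$ and vanishes at $Z=z$, hence at all the points $z+t\Pi u$. One factor vanishes for two values of $t$, so $\alpha_j\Pi u=0$ for some $j$. As $\Pi u$ has entries in $F$, this gives $\alpha\Pi u=0$.
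\end{proof}

\section{The main estimate}\label{sec:count}
By definable choice and cell decomposition, $S(\C)$ is a finite disjoint union of definable cells $C$, on each of which $S\to\mathfrak A_g$ has a continuous definable lift $(\tau,z):C\to\mathcal F_g$. Near each point of $C$ this is the restriction of a holomorphic lift. We write $z=\Pi b$ with $b\in[0,1)^{2g}$. Over $C$, we use the columns of $\Pi$ to identify endomorphisms with matrices in $\mat_{2g}(\Z)$, and $U$ with a subspace $U_C\subseteq\Q^{2g}$.

For $M\geq1$, let $\cE(M)$ be the set of $s\in S(\C)$ such that $\cA_s$ has an extra endomorphism $e$ and a non-zero endomorphism $f$ with $f(\sigma(s))=0$, both with matrix entries of absolute value at most $M$.

\begin{proposition}\label{prop:count}
For every $\eps>0$ and all $M\geq1$ we have $\#\cE(M)\ll_\eps M^\eps$.
\end{proposition}
\begin{proof}
It suffices to treat one cell $C$. For $e\in\mat_{2g}(\C)$, let $e_a$ be the matrix formed by the last $g$ columns of $\Pi e$. An integer matrix $e$ is an endomorphism of $\cA_s$ if and only if
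\begin{equation}\label{eq:linear}
\Pi e=e_a\Pi
\end{equation}
holds at $s$. These equations are linear in $e$, with coefficients in $\C[\tau]$. Let $\mathcal R$ be the complex vector space of the matrices for which they hold identically on the holomorphic lifts. An integer matrix in $\mathcal R$ is an endomorphism of all nearby fibers, among them very general ones, so it comes from $\en(\cA/S)$. Thus extra endomorphisms do not lie in $\mathcal R$.

Let $Y$ be the definable set of the $(e,f,x,s)\in\mat_{2g}(\R)^2\times\R^{2g}\times C$ such that $e$ and $f$ satisfy \eqref{eq:linear} at $s$, and
$$e\notin\mathcal R,\qquad fU_C\neq0,\qquad f\,b(s)=x .$$
Let $s\in\cE(M)\cap C$, with endomorphisms $e$ and $f$. Then $x=fb(s)$ is an integer vector with entries at most $2gM$. As $f$ is non-zero and kills $H_s$, Lemma \ref{lem:monodromy} gives $fU_C\neq0$. So $(e,f,x,s)\in Y$.

If the estimate fails, Proposition \ref{prop:HP} gives a real analytic path $t\mapsto(e,f,x,s)$ in $Y$ with $(e,f,x)$ semialgebraic and $s$ not constant. We restrict it to an open interval on which $s$ stays in a disc where $(\tau,z)$ is holomorphic. We work in the fraction field of the ring of complex-valued real analytic functions on this interval. By the identity theorem, $\tau$ and $z$ satisfy the same polynomial relations along the path as on the disc. Put $F=\C(\tau)$ and $L=\C(e,f,x)$. The field $L$ has transcendence degree at most $1$ over $\C$.

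Suppose that $L$ is not algebraic over $F$. Then $L$ and $F$ are algebraically independent over $\C$, hence linearly disjoint, because $\C$ is algebraically closed. Write $e=\sum\lambda_ie_i$, where the $e_i$ are constant matrices and the $\lambda_i$ form a basis of the $\C$-span of the entries of $e$. By linear disjointness, each $e_i$ satisfies \eqref{eq:linear} along the path, so $e_i\in\mathcal R$. Then $e(t)\in\mathcal R$ for all $t$, contrary to the definition of $Y$.

Hence $L$ is algebraic over $F$. Since $f_az=\Pi fb=\Pi x$, Lemma \ref{lem:transc} applies to each row of $f_a$ and gives $\Pi fu=f_a\Pi u=0$ for all $u\in U_C$. But $\Pi$ is injective on real vectors. So $fU_C=0$, again a contradiction.
\end{proof}

\section{A height inequality from \'etale covers}\label{sec:height}
In this section we prove Theorem \ref{thm:height}. We take as base point the point $s_0$ corresponding to $P_0$, and enlarge $k$ so that $s_0\in S(k)$.

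\subsection{Separating paths}
For $m\geq1$, the map $(u,n)\mapsto(\exp(u/m),n)$ identifies $\Lambda_s/m\Lambda_s$ with
$$\Lambda_s[m]=\{(x,n)\in\cA_s\times\Z:\ mx=n\sigma(s)\}\,/\,\Z\,(\sigma(s),m).$$
These groups are the fibers of a finite \'etale group scheme $\Lambda[m]$ over $S$, defined over $k$. For a prime $\ell$ we put $\Lambda_{s,\ell}=\Q_\ell\otimes\varprojlim\Lambda_s[\ell^j]$, where the transition maps are $(x,n)\mapsto(\ell x,n)$. In these terms $\nu(x,n)=n$ and $\tilde f(x,n)=f(x)$. So for $s\in S(\Qal)$, the linear form $\nu$ and the subspace $W_{s,\ell}=W_s\otimes\Q_\ell$ of $\Lambda_{s,\ell}$ have algebraic definitions, independent of the embedding of $\Qal$ into $\C$.

The scheme of isomorphisms from $\Lambda[m]$ to $\Lambda_{s_0}[m]\times_kS$ is finite \'etale over $S$ and has the $k$-point $o_m=(s_0,\mathrm{id})$. Let $S_m$ be the connected component containing $o_m$. It is geometrically connected. For any complex embedding, its points over $s$ are the reductions modulo $m$ of the parallel transports $\Lambda_s\to\Lambda_{s_0}$.

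An \emph{$\ell$-adic path at $s$} is a point over $s$ of $\varprojlim S_{\ell^j}(\Qal)$. It defines an isomorphism $\gamma:\Lambda_{s,\ell}\to\Lambda_{s_0,\ell}$ which preserves $\nu$. These paths form a torsor under the $\ell$-adic closure $\Gamma_\ell\subseteq G(\Q_\ell)$ of $\Gamma$. We say that $\gamma$ \emph{separates} if
$$\gamma(W_{s,\ell})\cap W_{s_0,\ell}\subseteq\ker\nu .$$
The point of the next lemma is that $n$ does not depend on $s$.

\begin{lemma}\label{lem:separate}
There is an integer $n\geq1$ with the following property. Every $s\in S(\Qal)$ with $\delta(s)+\delta(s_0)<g$ has a lift $s'\in S_{6^n}(\Qal)$ such that, for $\ell=2$ and for $\ell=3$, every $\ell$-adic path at $s$ which agrees with $s'$ modulo $\ell^n$ separates.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the finite-dimensional $\Q$-vector space of the functions on $G$ given by polynomials of degree at most $2g+1$ in the matrix entries.

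\emph{Step 1: the choice of $n$.} Let $\phi_\ell\in\mathcal P\otimes\Q_\ell$ be non-zero, for $\ell=2,3$. Expand the coefficients of $\phi_\ell$ in a basis of their $\Q$-span. This shows that the zeros of $\phi_\ell$ in $G(\Q)$ lie in a proper Zariski closed subset of $G$. As $G$ is irreducible and $\Gamma$ is dense in it, some $\gamma_0\in\Gamma$ satisfies $\phi_2(\gamma_0)\neq0$ and $\phi_3(\gamma_0)\neq0$. By continuity, there are $n$ and a neighborhood of $([\phi_2],[\phi_3])$ in $\PP(\mathcal P\otimes\Q_2)\times\PP(\mathcal P\otimes\Q_3)$ such that, for every pair $([\psi_2],[\psi_3])$ in it, $\psi_\ell$ has no zero on
\begin{equation}\label{eq:class}
\{\gamma\in\Gamma_\ell:\ \gamma\equiv\gamma_0\bmod\ell^n\}\qquad(\ell=2,3).
\end{equation}
The product of the two projective spaces is compact, so finitely many such neighborhoods cover it. Let $n$ be the largest of the corresponding integers. Then for every non-zero $\phi\in\mathcal P$ there is $\gamma_0\in\Gamma$ such that $\phi$ has no zero on either of the sets \eqref{eq:class}.

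\emph{Step 2: a polynomial attached to $s$.} Identify $\Lambda_s$ with $\Lambda_{s_0}$ by one parallel transport, so that the $\ell$-adic paths at $s$ become the elements of $\Gamma_\ell$. Write $W=W_s$ and $W'=W_{s_0}$, and let $W_0$ and $W_0'$ be their intersections with $\ker\nu$. For a point $\gamma$ of $G$ over any field extension of $\Q$,
\begin{equation}\label{eq:rank}
\dim(\gamma W+W')=\dim(\gamma W_0+W_0')+\begin{cases}2&\text{if }\gamma W\cap W'\subseteq\ker\nu,\\ 1&\text{otherwise.}\end{cases}
\end{equation}
Let $\rho$ be the maximum of $\dim(\gamma W_0+W_0')$ on $G$. It is attained at some $\gamma_1\in\Gamma$. Put $Z=\gamma_1W_0+W_0'$. Since $\rho\leq2\delta(s)+2\delta(s_0)<2g$, the space $Z$ is a proper subspace of $V_{s_0}\otimes\Q$. It contains $W_0'$, so by Lemma \ref{lem:monodromy} it does not contain $U$.

Choose $w\in W$ and $w'\in W'$ with $\nu(w)=\nu(w')=1$, and then $u\in U$ with $\gamma_1w+u-w'\notin Z$. Let $\gamma_2\in G(\Q)$ be $\gamma_1$ followed by $\lambda\mapsto\lambda+\nu(\lambda)u$. Then $\dim(\gamma_2W+W')=\rho+2$. Form the matrix whose columns are a basis of $W'$ and the image under $\gamma$ of a basis of $W$. One of its minors of size $\rho+2$ is a non-zero function $\phi\in\mathcal P$ of $\gamma$. By \eqref{eq:rank} and the maximality of $\rho$, every $\gamma\in\Gamma_\ell$ with $\phi(\gamma)\neq0$ separates.

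Now take $\gamma_0$ as in Step 1 for this $\phi$, and let $s'$ be its class modulo $6^n$.
\end{proof}

From now on we write $S'=S_{6^n}$ and $o=o_{6^n}$, and we call $s'$ a \emph{separating lift} of $s$. By Riemann--Roch there is a non-constant function $\xi\in k(S')$ whose only pole on the smooth completion of $S'$ is $o$. We will bound $\xi(s')$ at every place. Two primes are needed because $\ell$-adic paths give no information at the places above $\ell$.

\subsection{Finite places}
Let $v$ be a place of $k$ above a prime $p$, and choose $\ell\in\{2,3\}$ different from $p$. Fix any $k$-embedding of $\Qal$ into $\overline{k_v}$, and let $\C_v$ be the completion of $\overline{k_v}$.

\begin{lemma}\label{lem:invariants}
Let $s\in S(\Qal)$ be rational over a finite extension $L$ of $k_v$. The invariants of $\Gal(\overline{k_v}/L)$ in $\Lambda_{s,\ell}$ form a line, which lies in $W_{s,\ell}$ and not in $\ker\nu$.
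\end{lemma}
\begin{proof}
For an abelian variety over $L$, the group of $L$-points has a subgroup of finite index isomorphic to a power of $\Z_p$ \cite{Mat55}. In particular $\cA_s(L)_{\mathrm{tors}}$ is finite. So $\ker\nu$, which is the rational Tate module of $\cA_s$, has no non-zero invariants, and the invariants have dimension at most $1$.

For some $m\geq1$, the point $m\sigma(s)$ lies in such a subgroup of $H_s(L)$. This subgroup is uniquely $\ell$-divisible, so it contains unique points $x_j$ with $\ell^jx_j=m\sigma(s)$. The compatible system $(x_j,m)_j$ is an invariant vector with $\nu=m$. It lies in $W_{s,\ell}$ because all the $x_j$ lie in $H_s$.
\end{proof}

The next proof uses that $\ell$-adic local systems are constant on small $p$-adic discs. This is a case of a theorem of Kisin \cite{Kis99}. We include the argument, since we need the size of the discs.

\begin{lemma}\label{lem:finite}
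There are constants $C_v\geq1$, equal to $1$ for all but finitely many $v$, such that $|\xi(s')|_v\leq C_v$ for every separating lift $s'\neq o$ and every $k$-embedding $\Qal\to\overline{k_v}$.
\end{lemma}
\begin{proof}
For almost all $v$, the completion of $S'$ has good reduction, and $\{|\xi|_v>1\}$ is the residue disc of $o$ and is contained in $S'$. For these $v$ we put $C_v=1$. For each other $v$, we fix a closed disc in $S'$ centered at $o$ and choose $C_v$ so that it contains $\{|\xi|_v>C_v\}$. In both cases, if $|\xi(s')|_v>C_v$, then $s'$ lies in a closed rigid analytic disc $D\subseteq S'$ which is defined over $k_v$ and centered at $o$. Suppose that this happens.

For $j\geq n$, consider the pull-back to $D$ of the cover $S_{\ell^j}\to S_{\ell^n}$. Over $\C_v$ it is a torsor under a subgroup of the kernel of $\GL_{2g+1}(\Z/\ell^j)\to\GL_{2g+1}(\Z/\ell^n)$, which is an $\ell$-group. If it were non-trivial, $D_{\C_v}$ would have a connected cyclic \'etale cover of degree $\ell$. The ring of $D_{\C_v}$ is principal, so this cover would be obtained by adjoining an $\ell$-th root of a unit. But every unit is a constant times $1+y$ with $|y|<1$, and this is an $\ell$-th power because $\ell\neq p$.

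So the torsor is trivial, and it has a unique section through $o_{\ell^j}$. By uniqueness, these sections are compatible as $j$ varies and commute with $\Gal(\overline{k_v}/k_v)$. Their values at $s'$ form an $\ell$-adic path $\gamma$ at $s$ which agrees with $s'$ modulo $\ell^n$ and is fixed by $\Gal(\overline{k_v}/L)$, where $L=k_v(s')$. In other words, $\gamma:\Lambda_{s,\ell}\to\Lambda_{s_0,\ell}$ is equivariant for this group, so it maps the invariant line to the invariant line. By Lemma \ref{lem:invariants}, applied to $s$ and to $s_0$, the path $\gamma$ does not separate. This contradicts the choice of $s'$.
\end{proof}

\subsection{Archimedean places}

\begin{lemma}\label{lem:arch}
Let $s'\neq o$ be a separating lift of $s$. For every embedding $\iota:\Qal\to\C$ we have $|\iota(\xi(s'))|\leq T(s)^c$.
\end{lemma}
\begin{proof}
There are finitely many possibilities for the restriction of $\iota$ to $k$. We fix one, regard all our data as complex by means of $\iota$, and drop $\iota$ from the notation. The constructions of Section \ref{sec:locsys} apply to these conjugate data.

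Fix a small closed disc $D\subseteq S'(\C)$ around $o$, with a coordinate $q$ vanishing at $o$. Outside $D$ the function $\xi$ is bounded, and on $D$ we have $|\xi|\ll|q|^{-c}$. So we may assume that $s'\in D$, and we must bound $|q(s')|$ from below.

We trivialize $\Lambda$ and $V$ over $D$ with flat integral bases. The parallel transport inside $D$ gives a $2$-adic path at $s$ which agrees with $s'$ modulo $2^n$, so it separates. Thus, in our trivialization,
\begin{equation}\label{eq:disjoint}
W_s\cap W_{s_0}\subseteq\ker\nu .
\end{equation}
Let $f$ and $f_0$ be given by Proposition \ref{prop:arith}(2) for $\sigma(s)$ and $\sigma(s_0)$. Then $\tilde f$ and $\tilde f_0$ are integer matrices with kernels $W_s$ and $W_{s_0}$. The matrix $\tilde f_0$ is fixed. Since $D$ is compact, the entries of $\tilde f$ are $\ll\nm f\leq T(s)^c$. By \eqref{eq:disjoint} there are rational row vectors $a$ and $a_0$ with
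$$\nu=a\tilde f+a_0\tilde f_0 .$$
By Cramer's rule we can choose their entries to be at most $T(s)^c$ in absolute value.

For $t\in S(\C)$, the kernel of the real linear map $\Lambda_t\otimes\R\to\Lie\cA_t$, $(u,n)\mapsto u$, contains a unique vector $w_t$ with $\nu(w_t)=1$. It depends real analytically on $t$, so $|w_s-w_{s_0}|\ll|q(s')|$. By the definition of $\tilde f$ and $\tilde f_0$, we have $\tilde f(w_s)=0$ and $\tilde f_0(w_{s_0})=0$. Therefore
\[
1=\nu(w_{s_0})=a\tilde f(w_{s_0}-w_s)\ll T(s)^c\,|q(s')| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Let $s\neq s_0$ satisfy $\delta(s)+\delta(s_0)<g$, and let $s'$ be a separating lift of $s$. Summing the bounds of Lemmas \ref{lem:finite} and \ref{lem:arch} over all places gives $\hW(\xi(s'))\ll\log T(s)$. The curve $S'$ and the non-constant function $\xi$ do not depend on $s$, so the height machine on the completion of $S'$ gives $h(s)\ll1+\hW(\xi(s'))$. Hence $h(s)\ll\log h(s)+\log d(s)$, and so $h(s)\ll\log d(s)$.
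\end{proof}

\section{Fibers with a CM factor}\label{sec:CM}
We now show that no factor of $\cA'_s$ can have much smaller height than $s$.

\begin{proposition}\label{prop:factor}
For every $s\in S(\Qal)$ and every non-zero abelian subvariety $X\subseteq\cA'_s$,
$$h(s)\ll\max\{1,h_F(X)\}+\log\chi(X).$$
\end{proposition}
\begin{proof}
The statement is invariant under finite base change. By Gabber's lemma \cite[\S1]{Del85}, we may assume that $\cA'$ extends to a semiabelian scheme over a proper model of $\overline S$ over the ring of integers of $k$. Let $\omega$ be its vector bundle of invariant differentials.

We use the decomposition of Fujita and Koll\'ar \cite{Kol87} (see also \cite{CD17}). Over $\overline S_\C$ we have $\omega=\omega^+\oplus\omega^0$, where the sum is orthogonal for the Hodge metric, $\omega^+$ is ample or zero, and $\omega^0$ is spanned by a unitary local subsystem $\mathbb L$ of the first cohomology of $\cA'$. In particular $\omega$ is nef. The subbundle $\omega^+$ is the positive part of the Harder--Narasimhan filtration, so it is defined over $k$.

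Let $\omega_X$ be the space of invariant differentials on $X$. We claim that the restriction $\omega^+_s\to\omega_X$ is non-zero. Otherwise the orthogonal complement of the kernel of $\omega_s\to\omega_X$ lies in $\mathbb L_s$. This complement consists of the forms pulled back from $\cA'_s/X^\perp$, where $X^\perp$ is the abelian subvariety orthogonal to $X$. So $H^1(\cA'_s/X^\perp,\Z)\subseteq\mathbb L_s+\overline{\mathbb L}_s$. Monodromy preserves a positive definite form on the latter space, so these integral classes have finite orbits. By the theorem of the fixed part \cite[\S4.1]{Del71}, $\cA'$ then has a non-zero isotrivial factor, contrary to its definition.

Let $r=\dim X$, and let $\mathcal M\subseteq\bigwedge^r\omega$ be the image of $\omega^+\otimes\bigwedge^{r-1}\omega$ on $\overline S$. It is ample, as a quotient of the tensor product of an ample and a nef bundle. By the claim, $\mathcal M_s\to\det\omega_X$ is surjective. It defines a point $x$ over $s$ in the projective bundle of rank one quotients of $\mathcal M$. Since $\mathcal O(1)$ is ample there,
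\begin{equation}\label{eq:ample}
h(s)\ll\max\{1,h_{\mathcal O(1)}(x)\}.
\end{equation}
We give $\mathcal M$ the norms induced by the integral model of $\bigwedge^r\omega$ at the finite places, and continuous Hermitian metrics on $\overline S$ at the archimedean places. Up to $O(1)$, the height $h_{\mathcal O(1)}(x)$ is the normalized Arakelov degree of $\det\omega_X$ with the quotient norms.

We compare these with a second family of norms on $\det\omega_X$: those of the N\'eron model at the finite places, and those defined by the polarization at the archimedean places. The Faltings norm is a constant times $\chi(X)^{1/2}$ times the polarization norm. So the degree for the second family is $h_F(X)+\frac12\log\chi(X)+O(1)$.

For the second family, the map $\mathcal M_s\to\det\omega_X$ has norm at most $1$ at each finite place, because $X\to\cA'_s$ extends to the N\'eron models. The Hodge metric has logarithmic singularities along $\overline S\setminus S$ \cite{Sch73}. So at an embedding $\iota$ the map has norm $\ll(1+\lambda_\iota(s))^c$, where $\lambda_\iota\geq0$ is a local height for $\overline S\setminus S$. The average of the $\lambda_\iota(s)$ is $O(h(s))$. By concavity of the logarithm, we obtain
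$$h_{\mathcal O(1)}(x)\leq h_F(X)+\tfrac12\log\chi(X)+O(\log h(s)).$$
Together with \eqref{eq:ample}, this proves the proposition.
\end{proof}

\begin{corollary}\label{cor:CM}
If $s\in S(\Qal)$ and $\cA'_s$ has a non-zero CM abelian subvariety, then $\cA_s$ is exceptional and $h(s)\leq d(s)^c$.
\end{corollary}
\begin{proof}
Some isotypic component $X$ of $\cA'_s$ has CM. If $\cA_s$ were not exceptional, then $X$ and its endomorphism algebra would come from the generic fiber of $\cA'$. This would give a CM factor of $\cA'$, which would be isotrivial. So $\cA_s$ is exceptional.

A CM abelian variety over a number field $K$ has Faltings height at most $c[K:\Q]^c$, with $c$ depending only on its dimension (\cite[Lemma 9.1]{Fer26a}, based on \cite{Tsi18}). Hence $h_F(X)\leq d(s)^c$. By Proposition \ref{prop:arith}(3) we have $\log\chi(X)\ll\log T(s)$, and Proposition \ref{prop:factor} gives the bound.
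\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proposition}\label{prop:criterion}
For every $\kappa>0$, there are only finitely many $s\in\cE$ with $h(s)\leq d(s)^\kappa$.
\end{proposition}
\begin{proof}
Let $s$ be such a point and put $d=d(s)$. Its conjugates over $k$ also lie in $\cE$ and have the same height and degree. Let $t$ be one of them. One element $e$ of the basis in Proposition \ref{prop:arith}(1) is an extra endomorphism of $\cA_t$. The endomorphism $f$ in Proposition \ref{prop:arith}(2) is non-zero, since $\delta(t)<g$. By \eqref{eq:matrix}, the matrices of $e$ and $f$ have entries at most $T(s)^c\leq d^{\kappa'}$, where $\kappa'$ does not depend on $s$. So all conjugates of $s$ lie in $\cE(d^{\kappa'})$.

Proposition \ref{prop:count} with $\eps=1/(2\kappa')$ gives $d\ll d^{1/2}$. Thus $d(s)$ is bounded, and so is $h(s)$. We conclude by Northcott's theorem.
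\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If some point satisfies (a), then $\delta_0<g$, so $\delta_0=\delta(P_0)$ for an algebraic point $P_0$. By Theorem \ref{thm:height}, all the points satisfying (a) have $h(s)\ll\log d(s)$. By Corollary \ref{cor:CM}, the points satisfying (b) lie in $\cE$ and have $h(s)\leq d(s)^c$. In both cases Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) is Theorem \ref{thm:main}(a) with $\delta_0=0$.

In parts (2) and (3) all the points under consideration satisfy $\delta(s)\leq g-2$. If $\cA_s$ is not exceptional, then a multiple of the endomorphism $f$ of Proposition \ref{prop:arith}(2) extends to $\cA$. Its kernel is a flat subgroup scheme of codimension at least $2$ containing $\sigma(s)$. By \cite[Theorem 1.1]{BC20}, this happens for only finitely many $s$.

For the exceptional fibers it suffices to check that $\delta(s)+\delta_0<g$. This is clear if $\delta(s)<g/2$, and also if $\delta(s)\leq g-2$ and $\delta_0\leq1$. Finally, if $g\leq3$, then $\delta(s)\leq g-2$ implies $\delta(s)<g/2$.
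\end{proof}

\section{Proof of Theorem \ref{thm:surfaces}}\label{sec:surfaces}
We need a case of Lang's height conjecture with polynomial dependence on the degree. The proof is the averaging argument of Hindry and Silverman \cite{HS99}. For an elliptic curve $E$, let $\hh_E$ be the canonical height attached to the origin.

\begin{lemma}\label{lem:lang}
Let $\Sigma$ be a finite set of primes. There is $C=C(\Sigma)$ with the following property. Let $E$ be an elliptic curve over a number field $K$ of degree $D$. Suppose that its invariant $j$ is integral outside $\Sigma$ and that $\hW(j)\geq C\log(2D)$. Then $\#E(K)_{\mathrm{tors}}\leq CD$, and $\hh_E(Q)\geq\hW(j)/(CD)^3$ for every non-torsion $Q\in E(K)$.
\end{lemma}
\begin{proof}
Let $\lambda_w$ be the N\'eron function at a place $w$ of $K$. For distinct points $Q_1,\dots,Q_M$ with $M\geq2$, the inequalities of Elkies and Hindry--Silverman (see \cite{HS99,BP05}) give
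$$\sum_{i\neq i'}\lambda_w(Q_i-Q_{i'})\geq-\frac M{12}\log^+|j|_w-c_wM\log M,$$
where $c_w=0$ at finite places and $c_w$ is an absolute constant at archimedean places.

By hypothesis, some place $v$ has $\log|j|_v\geq\hW(j)/(\#\Sigma+1)$. The Tate uniformization at $v$ gives a homomorphism $r:E(K)\to\R/\Z$, $r=\log|u|_v/\log|q|_v$. The $q$-expansion of $\lambda_v$ shows that
$$\lambda_v(Q)\geq\tfrac12B_2(r(Q))\log|j|_v-O(1),$$
where $B_2$ is the periodic second Bernoulli polynomial. We have $B_2(r)\geq1/12$ when $r$ is within $1/12$ of an integer.

Among any $12M$ distinct points of $E(K)$, there are $M$ whose images under $r$ lie in an arc of length $1/12$. For these points we use the second inequality at $v$, which has weight at least $1/D$, and the first one at all other places. If $C$ is large, we get
$$\frac1{M(M-1)}\sum_{i\neq i'}\hh_E(Q_i-Q_{i'})\geq\frac{c_1\hW(j)}D-\frac{c_2(\hW(j)+\log M)}M,$$
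with $0<c_1\leq c_2$ depending only on $\Sigma$. Take $M=\lceil4c_2D/c_1\rceil$. If $C$ is large, then $\log M\leq\hW(j)$, and the right-hand side is at least $c_1\hW(j)/(2D)$. Hence $E(K)$ has fewer than $12M$ torsion points. Applying the bound to $Q,2Q,\dots,12MQ$ gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
In case (i), the level structure forces good reduction, so we may take $S=\overline S$. We may assume that $\cA$ is not isotrivial, since otherwise $\cE$ is empty. Elliptic schemes over complete curves are isotrivial, so $\cA_{\bar\eta}$ is then simple. In case (ii) we take $\cA=E_1\times_SE_2$ with the product polarization, and call the invariants $j_1$ and $j_2$. In both cases we can take $\cA'=\cA$.

By Theorem \ref{thm:main}, it suffices to consider the $s\in\cE$ with $\delta(s)=1$ such that $\cA_s$ has no CM factor. By Proposition \ref{prop:criterion}, we may also assume that $h(s)>d(s)^\kappa$, for a constant $\kappa$ as large as we wish.

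We first note that $\cA_s$ has potentially good reduction outside a fixed finite set $\Sigma$ of primes. In case (i) this follows by spreading out $\cA$ over a proper model of $S$. In case (ii) the curves $E_{1,s}$ and $E_{2,s}$ are isogenous, so they have the same reduction type. As $j_1$ and $j_2$ have no common pole,
\begin{equation}\label{eq:poles}
\min\{|j_1(s)|_v,|j_2(s)|_v\}\leq C_v
\end{equation}
at every place, where $C_v$ depends only on the place of $\Q$ below $v$ and is almost always $1$. The claim follows.

Put $H=H_s$ and $N=\chi(H)$. As the polarization is principal, $\chi(H^\perp)=N$ and $\cA_s/H\cong H^\perp$. Proposition \ref{prop:arith}(3) gives $\log N\ll\log T(s)\ll\log h(s)$. If $\kappa$ is large, Proposition \ref{prop:factor} shows that $h_F(H)$ and $h_F(H^\perp)$ are $\gg h(s)$. The same then holds for the heights of the two $j$-invariants, and Lemma \ref{lem:lang} applies to both curves over $k(s)$.

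The image of $\sigma(s)$ in $\cA_s/H$ is therefore a torsion point of order $m\ll d(s)$. The point $m\sigma(s)\in H$ is not torsion, so
$$\frac{N\,h(s)}{d(s)^3}\ll 2N\,\hh_H(m\sigma(s))=m^2\,\hh(\sigma(s))\ll d(s)^2h(s).$$
Hence $N\ll d(s)^5$.

In case (i), let $f$ be $mN$ times the orthogonal projector onto $H^\perp$. It is an endomorphism, it kills $\sigma(s)$, and $\nm f\ll d(s)^6$. It is extra, because it is neither zero nor an isogeny while $\cA_{\bar\eta}$ is simple. Since $S(\C)$ is compact, \eqref{eq:matrix} shows that all conjugates of $s$ over $k$ lie in $\cE(c\,d(s)^6)$. By Proposition \ref{prop:count}, $d(s)$ is bounded. So $s$ lies in $\cE(M)$ for a fixed $M$, and this set is finite by the same proposition.

In case (ii), suppose first that $H$ is one of the two factors. Then one component of $\sigma(s)$ is torsion, and $h(s)$ is bounded by Silverman's theorem \cite{Sil83}. Otherwise the projections $H\to E_{i,s}$ are isogenies of degree at most $N$, so $E_{1,s}$ and $E_{2,s}$ are linked by an isogeny of degree at most $N^2$. An isogeny changes $\log|1/q|_v$, for the reduced Tate parameter $q$, by a factor at most its degree. Thus
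$$\log^+|j_1(s)|_v\leq N^2\bigl(\log^+|j_2(s)|_v+c_v\bigr),$$
where $c_v=0$ at finite places and $c_v$ is an absolute constant at archimedean places. Together with \eqref{eq:poles}, this gives $\hW(j_1(s))\ll N^2$, so $h(s)\ll d(s)^{10}$. In both situations Proposition \ref{prop:criterion} completes the proof.
\end{proof}

\end{document}
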